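\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\bL}{\mathbb{L}}
\newcommand{\bT}{\mathbb{T}}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cO}{\mathcal O}
\newcommand{\cR}{\mathcal R}
\newcommand{\cT}{\mathcal T}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\eps}{\varepsilon}
\newcommand{\lra}{\leftrightarrow}

\title{Sharp asymptotics for $p_c$ in range-$R$ bond percolation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The first correction to the mean-field value of the critical probability of range-$R$ bond percolation is determined, with its constant, in every dimension $d\ge2$. In $d=2,3$ the constant is the critical value of the measure-valued SIR epidemic, as conjectured by Frei and Perkins. In $d=4,5,6$ it is the explicit constant conjectured by Perkins and Zheng and by van der Hofstad and Sakai. The key ingredients in low dimensions are a scaling limit for the epidemic and a finite-size criterion for percolation that is uniform in the range.
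\end{abstract}

\section{Introduction}

\subsection{Range-$R$ bond percolation and the main result}

Let $d\ge2$ and $R\in\mathbb N$, and write $\|\cdot\|$ for the $l^\infty$ norm. Join $x,y\in\Z^d$ by an edge if $0<\|x-y\|\le R$, so that every vertex has $V=(2R+1)^d-1$ neighbours. Declare the edges open independently with probability $p$. The critical probability $p_c=p_c(R)$ is the infimum of those $p$ for which the open cluster of the origin is infinite with positive probability.

Penrose \cite{Pen93} proved that $Vp_c\to1$ as $R\to\infty$. To discuss the next term, set
\[
N=\begin{cases}R^{d-1},&d=2,3,\\ [R^4/\log R],&d=4,\\ R^d,&d\ge5,\end{cases}
\qquad
b_d=\begin{cases}\theta_c(d),&d=2,3,\\ 9/(2\pi^2),&d=4,\\ f_2(0)+\sum_{s\ge3}\frac{s+1}2f_s(0),&d\ge5.\end{cases}
\]
Here $f_s$ is the density of a sum of $s$ independent uniform points of $[-1,1]^d$, and $\theta_c(d)\in(0,\infty)$ is the critical value of the measure-valued epidemic in Theorem \ref{t:LPZ} below.

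For $d>6$, van der Hofstad and Sakai \cite{HS05} showed by the lace expansion that $Vp_c-1\sim b_d/N$, and they conjectured the same for $d=5,6$. The corresponding conjecture for $d=4$ is due to Perkins and Zheng (see \cite{Hong2}). For $d=4,5,6$, Hong \cite{Hong2} obtained a lower bound of order $1/N$, with the constant $b_4$ in $d=4$ and with a constant smaller than $b_d$ in $d=5,6$. We know of no earlier upper bound of this order in these three dimensions. For $d=2,3$ the relation $Vp_c-1\sim b_d/N$ was conjectured by Frei and Perkins \cite{FP16}. They proved $Vp_c-1\ge c/N$, and Hong \cite{Hong1} proved $Vp_c-1\le C/N$ for large $R$, with unspecified constants. We prove all of these conjectures.

\begin{theorem}\label{t:main}
For every $d\ge2$,
\[
\lim_{R\to\infty}N\big(Vp_c(R)-1\big)=b_d .
\]
In particular, $Vp_c(R)-1\sim\theta_c(d)/R^{d-1}$ in $d=2$ and $d=3$.
\end{theorem}

The case $d>6$ and the lower bound in $d=4$ are not new, but the proof covers them at no extra cost.

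\medskip\noindent{\bf Convention on constants.} Positive constants $C,c$ may change from line to line. They may depend on $d$, on the parameters $\theta$ below and on a fixed time horizon, but never on $R$. Further dependence is shown by a subscript or stated. Every assertion is meant for $R$ large in terms of the parameters already fixed, and $o(1)$ refers to $R\to\infty$.

\subsection{SIR epidemic models}

From now on the graph is rescaled to have vertex set $\bL=h\Z^d$ with $h=1/(R\sqrt N)$. Neighbours are then at distance at most $N^{-1/2}$. In $d=2,3$ we have
\begin{equation}\label{e:scales}
h^{-d}=N^3,\qquad cN^{3-d/2}\le V\le CN^{3-d/2}.
\end{equation}
Let $Q_r(x)=\{y\in\R^d:\|y-x\|\le r\}$. When speaking of vertices, we identify a subset of $\R^d$ with its intersection with $\bL$. For $\theta\in\R$ put
\[
\lambda=1+\theta/N,\qquad p=p(\theta)=\lambda/V,
\]
and let $\P_\theta$ be the law of percolation with this parameter. We write $A\lra B$ if an open path, possibly of length zero, joins $A$ to $B$.

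Given a finite set $\eta_0\subset\bL$, let $\eta_n$ be the set of vertices at distance $n$ from $\eta_0$ in the open graph, and let $\rho_n=\bigcup_{j<n}\eta_j$. These are the infected and the recovered sites of an SIR epidemic. Given the epidemic up to time $n$, the edges with no endpoint in $\rho_n$ keep their original law. Define
\[
X^R_t=\frac1N\sum_{x\in\eta_{[Nt]}}\delta_x\in M_F(\R^d),
\]
where $M_F(\R^d)$ is the space of finite measures with the weak topology.

Let $d=2$ or $3$. The measure-valued epidemic started from $\mu$ is a continuous $M_F(\R^d)$-valued process $X$ such that for all $\phi\in C_c^2(\R^d)$,
\begin{equation}\label{e:MP}
X_t(\phi)=\mu(\phi)+\int_0^tX_s\Big(\frac{\Delta\phi}6+\theta\phi\Big)ds-\int_0^tX_s(L_s\phi)\,ds+M_t(\phi).
\end{equation}
Here the local time $L_t$ is the density of $\int_0^tX_s\,ds$, and $M(\phi)$ is a continuous martingale with quadratic variation $\int_0^tX_s(\phi^2)ds$. Call $\mu\in M_F(\R^d)$ \emph{regular} if it has compact support and its convolution with $\int_0^t(2\pi s)^{-d/2}e^{-|x|^2/2s}ds$ is jointly continuous in $(t,x)\in[0,\infty)\times\R^d$. Lebesgue measure on a cube is regular.

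\begin{theorem}[Lalley, Perkins and Zheng {\cite[Theorems 1.2, 1.3, 2.2]{LPZ14}}]\label{t:LPZ}
Let $d=2$ or $3$. There is $\theta_c(d)\in(0,\infty)$ such that the following holds for every regular $\mu\ne0$.

(a) The martingale problem \eqref{e:MP} has a solution, which is unique in law.

(b) If $\theta<\theta_c(d)$, then a.s. $X_t=0$ for large $t$. If $\theta>\theta_c(d)$, then with positive probability $X_t\ne0$ for all $t$.

(c) For every compact set $B$, a.s. $X_t(B)=0$ for large $t$.
\end{theorem}

We follow the normalization of \cite{FP16}. The generator in \cite{LPZ14} is $\Delta/2$, and by scaling our $\theta_c(d)$ is $3^{(d-1)/2}$ times the critical value there.

Our first ingredient is the following limit theorem, also conjectured in \cite{FP16}. Lalley and Zheng \cite{LZ10} proved its analogue for a village model, and \cite{FP16} reports an unpublished proof by Zheng for $d=2$.

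\begin{theorem}\label{t:conv}
Let $d=2$ or $3$ and $\theta\in\R$. If $X_0^R\to\mu$ in $M_F(\R^d)$ and $\mu$ is regular, then under $\P_\theta$ the processes $X^R$ converge weakly in $D([0,\infty),M_F(\R^d))$ to the solution of \eqref{e:MP}.
\end{theorem}

The proof rests on the identity $\int_0^tX_s(L_s\phi)ds=\frac12\int L_t^2\phi\,dx$. Because of it, an $L^2$ estimate for the discrete local time suffices, and this is easily obtained from the Fourier transform.

Convergence on bounded time intervals does not by itself give convergence of critical values. The second ingredient closes this gap.

\begin{proposition}\label{p:crit}
Let $d=2$ or $3$ and $0\le\theta_0<\theta_1$. There is $\eps_0>0$ with the following property. For every integer $m\ge1$ there are integers $n>m$ and $R_0$ such that if $R\ge R_0$ and
\[
\P_{\theta_0}\big(Q_m(0)\lra Q_n(0)^c\big)\ge1-\eps_0,
\]
then $p_c(R)\le p(\theta_1)$.
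\end{proposition}

The proof uses sprinkling and steering as in Grimmett and Marstrand \cite{GM90}. The idea of passing through a chain of target boxes is taken from Kozma and Nitzan \cite{KN24}; see also \cite{MT17}. Those arguments open or close prescribed edges, at a cost that is not uniform in $R$, whereas here $p$ may be increased only by a fraction of order $1/N$. We show instead that clusters crossing an annulus have random walk capacity bounded below, and that such a small increase joins two sets of this kind with probability bounded below.

\subsection{Branching envelope}\label{s:env}

Let $D$ be the uniform law on the neighbours of $0$, let $D_n$ be its $n$-fold convolution, and let $(S_n)$ be the random walk with step law $D$.

The \emph{envelope} is the branching random walk, started from one particle at each site of $\eta_0$, in which a particle has one child at each neighbouring site independently with probability $p$. Write $Y_u$ for the position of a particle $u$. Give the particles independent uniform labels, and order them by generation and then by label. A \emph{collision} is a pair $(u,u')$ with $Y_u=Y_{u'}$ and $u'$ earlier than $u$; we say that $u$ \emph{suffers} it. The initial particles are \emph{retained}, and any other particle is retained if its parent is retained and no earlier retained particle has the same position. The retained particles perform a breadth-first exploration of percolation, so we may take $\eta_n$ to be the set of their positions in generation $n$. A particle is \emph{clean} if neither it nor any of its ancestors suffers a collision. Clean particles are retained.

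Sums over particles are always estimated by the following first moment bound. The expected sum of a nonnegative function of the positions, over all copies of a given family tree with $e$ edges, is at most $\lambda^e$ times the mean of that function when the $e$ displacements are independent with law $D$.

For $\theta\ge0$, call a percolation \emph{$\theta$-bounded} if its edges are independent and each is open with probability at most $p(\theta)$. This class is closed under deleting edges, and its breadth-first exploration is contained in the envelope. The probability $s_n$ that a single particle has descendants in generation $n$ satisfies $s_{n+1}=1-(1-ps_n)^V\le\lambda s_n(1-cs_n)$. Hence in $\theta$-bounded percolation
\begin{equation}\label{e:surv}
\P(\text{some vertex is at graph distance $n$ from $x$})\le C/n,\qquad1\le n\le N.
\end{equation}

In $d\ge4$ only collisions between close relatives matter, and the main theorem comes from the next two results. This picture goes back to work on the contact process by Bramson, Durrett and Swindle \cite{BDS89} and Durrett and Perkins \cite{DP99}. It was developed for SIR epidemics in \cite{Hong2,Hong3}.

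\begin{proposition}\label{p:mean}
Let $d\ge4$, $\theta\ge0$, $\eta_0=\{0\}$, $0<\eps\le1$ and $n=[\eps N]$. With $C$ independent of $\eps$,
\begin{align}
\E(\text{number of clean particles in generation }n)&\ge e^{\theta\eps}(1-b_d\eps)-o(1),\label{e:meanlow}\\
\E|\eta_n|&\le e^{\theta\eps}(1-b_d\eps+C\eps^2)+o(1).\label{e:meanup}
\end{align}
\end{proposition}

\begin{proposition}\label{p:high}
If $d\ge4$ and $\theta>b_d$, then $p_c(R)\le p(\theta)$ for large $R$.
\end{proposition}

\noindent{\bf Organization of the paper.} Section \ref{s:main} deduces Theorem \ref{t:main} from the results just stated. Section \ref{s:prelim} collects random walk and one-arm estimates. Theorem \ref{t:conv} is proved in Section \ref{s:conv} and Proposition \ref{p:crit} in Section \ref{s:crit}. Sections \ref{s:mean} and \ref{s:high} contain the proofs of Propositions \ref{p:mean} and \ref{p:high}.

\section{Proof of the main result}\label{s:main}

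Write $\Theta_R=N(Vp_c-1)$, so that $p_c=p(\Theta_R)$. In $d=2,3$ let $\mu$ be Lebesgue measure on $Q_1(0)$.

\subsection{The lower bound in $d=2,3$}

Fix $0\le\theta<\theta_c(d)$ and work under $\P_\theta$. Let $Y=N^{-2}|\{x\in Q_1(0):x\lra\infty\}|$.

\begin{lemma}\label{l:second}
$\E Y^2\le C$.
\end{lemma}

\begin{proof}
Suppose that $x\lra\infty$ and $y\lra\infty$. If their graph distance exceeds $2N$, then the graph balls of radius $N$ about them are disjoint. Exploring one ball and then the other, we see from \eqref{e:surv} that this case has probability at most $C/N^2$. Otherwise an open self-avoiding path of length $n\le2N$ joins $x$ to $y$, and one of its vertices is connected to infinity without using its edges. This case has probability at most $\sum_{n\le2N}\lambda^nD_n(x-y)(n+1)C/N$, whose sum over $y$ is at most $CN$. There are at most $CN^3$ vertices in $Q_1(0)$, so $\E(N^2Y)^2\le CN^4$.
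\end{proof}

Let $\eta_0=\eta_0^R$ be any deterministic sets with $X_0^R\to\mu$. Given $\eps>0$, choose $T$ with $\P(X_T\ne0)<\eps$. By Theorem \ref{t:conv}, $\limsup\P(X_T^R(1)\ge\eps)\le\eps$. Given the epidemic up to time $[NT]$, each infected site is connected to infinity outside the recovered set with probability at most $C/N$. Thus $\limsup\P(\eta_0\lra\infty)\le C\eps$, and so $\P(\eta_0\lra\infty)\to0$.

Now let $\eta_0$ contain each vertex of $Q_1(0)$ independently with probability $N^{-2}$. Then $X_0^R\to\mu$ in probability, so again $\P(\eta_0\lra\infty)\to0$. This probability is at least $1-\E e^{-Y}$. Hence $Y\to0$ in probability, and $\E Y\to0$ by Lemma \ref{l:second}. In other words, $N\P_\theta(0\lra\infty)\to0$.

The mean-field bound \cite[Theorem 1.1]{DT16} states that on a locally finite transitive graph the percolation probability at $p>p_c$ is at least $1-\log(1-p_c)/\log(1-p)$, which is at least $1-p_c/p$. Therefore $\theta-\Theta_R\le\lambda N\P_\theta(0\lra\infty)\to0$. We conclude that $\liminf\Theta_R\ge\theta_c(d)$.

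\subsection{The upper bound in $d=2,3$}

Fix $\theta_c(d)<\theta_0<\theta_1$, and suppose that $\Theta_R>\theta_1$ along a sequence of values of $R$. After passing to a subsequence, we may assume that the limits
\[
a_n=\lim_R\P_{\theta_0}\big(Q_1(0)\lra Q_n(0)^c\big),\qquad n\ge1,
\]
exist. They decrease to some $a\ge0$. Let $s>0$ be the survival probability of $X$ started from $\mu$ with parameter $\theta_0$. By Theorem \ref{t:LPZ}(c), $\P(X_T(Q_n(0)^c)>0)\to s$ as $T\to\infty$. The set of measures charging $Q_n(0)^c$ is open. So Theorem \ref{t:conv}, applied with $\eta_0\subset Q_1(0)$, gives $a_n\ge s$. Hence $a>0$.

Let $\eps_0$ be as in Proposition \ref{p:crit}. Choose $j$ with $(1-a)^j<\eps_0/2$, and then $n_0$ with $j(a_{n_0}-a)<\eps_0/2$. Choose $m$ so large that $Q_m(0)$ contains $j$ disjoint cubes $Q_{n_0+1}(x_i)$ with $x_i\in\bL$. The events $\{Q_1(x_i)\lra Q_{n_0}(x_i)^c\}$ are independent, and $Q_n(0)\subset Q_{n+m}(x_i)$. So for every $n>m$,
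\[
\liminf_R\P_{\theta_0}\big(Q_m(0)\lra Q_n(0)^c\big)\ge1-(1-a_{n_0})^j-j(a_{n_0}-a_{n+m})>1-\eps_0 .
\]
Proposition \ref{p:crit} now gives $\Theta_R\le\theta_1$ for large $R$ in our sequence, a contradiction. Thus $\limsup\Theta_R\le\theta_c(d)$.

\subsection{The case $d\ge4$}

The upper bound is Proposition \ref{p:high}. For the lower bound, let $0\le\theta<b_d$ and $\eta_0=\{0\}$. By \eqref{e:meanup} we can choose $\eps$ so that $\E|\eta_n|<1$ for $n=[\eps N]$ and large $R$. We finish as in \cite{FP16}. Every vertex of $\rho_{n+j}\setminus\rho_n$ is joined to $\eta_n$ by an open path of length less than $j$ that avoids $\rho_n$. Hence
\[
\E|\rho_j|\le\E|\rho_{n+j}|\le\E|\rho_n|+\E|\eta_n|\,\E|\rho_j|.
\]
It follows that $\sup_j\E|\rho_j|<\infty$, so $p(\theta)\le p_c$. This completes the proof of Theorem \ref{t:main}.\qed

\section{Preliminaries for random walk and percolation}\label{s:prelim}

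Put $\beta_n=V^{-1}n^{-d/2}$, $e_k(x)=e^{ik\cdot x}$, $\hat D(k)=\sum_xD(x)e_k(x)$ and $\bT=[-\pi/h,\pi/h]^d$.

\begin{lemma}\label{l:rw}
(i) $D_n(x)\le C\beta_n$ for all $n\ge1$ and $x\in\bL$.

(ii) As $\min(n,R)\to\infty$, uniformly in $x\in\bL$,
\[
R^dn^{d/2}D_n(x)-(3/2\pi)^{d/2}e^{-3N|x|^2/(2n)}\to0 .
\]

(iii) $1-\hat D(k)\ge c\min(|k|^2/N,1)$ on $\bT$, and $\int_\bT|\hat D(k)|dk\le Ch^{-d}V^{-1}(\log R)^d$.

(iv) $\P(\max_{j\le n}\|S_j\|>r)\le Cn/(Nr^2)$ for all $n\ge1$ and $r>0$.
\end{lemma}

\begin{proof}
Part (i) and the first bound in (iii) are in \cite[Section 1.1 and Appendix A]{HS05}. Part (ii) is in \cite[Appendix A]{Hong1}. For the second bound in (iii), note that $V\hat D+1$ is a product of $d$ Dirichlet kernels of order $R$, each with $L^1$ norm at most $Ch^{-1}\log R$. Part (iv) is Doob's inequality.
\end{proof}

Let $q(r)$ be the supremum of $\P(x\lra Q_r(x)^c)$ over all $x$ and all $\theta$-bounded percolations.

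\begin{lemma}\label{l:arm}
We have $q(r)\le C/(Nr^2)$ for $0<r\le1$. Moreover, if $4N^{-1/2}\le r\le1$ and $n\le N$, then in $\theta$-bounded percolation
\begin{equation}\label{e:fast}
\P\big(\text{an open path of length at most $n$ joins $x$ to }Q_r(x)^c\big)\le\frac{C_1n}{Nr^2}\,q(r/4).
\end{equation}
\end{lemma}

\begin{proof}
Take a self-avoiding path as in \eqref{e:fast}, and cut it at its first vertex $y$ outside $Q_{r/2}(x)$. The remainder joins $y$ to $Q_{r/4}(y)^c$ without using the edges of the first part. Summing over the first part gives the bound $\lambda^n\P(\max_{j\le n}\|S_j\|>r/2)\,q(r/4)$, and \eqref{e:fast} follows. We may assume $C_1\ge1$.

Together with \eqref{e:surv}, this gives $q(r)\le C/n+C_1nq(r/4)/(Nr^2)$. If $Nr^2\ge32C_1$, take $n=[Nr^2/(32C_1)]$ to get
\[
Nr^2q(r)\le C+\tfrac12N(r/4)^2q(r/4).
\]
If $Nr^2<32C_1$, the left side is at most $32C_1$. Iteration proves the first claim.
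\end{proof}

\section{Convergence of the SIR epidemic in $d=2,3$}\label{s:conv}

We prove Theorem \ref{t:conv}. Fix $T>0$; suprema over $t$ are taken over $[0,T]$. Until we pass to the limit, we omit the superscript $R$. We write $D\phi$ for $D*\phi$ and identify $\eta_j$ with its indicator function.

\subsection{Martingale problem}

Given the epidemic up to time $j$, the events $\{y\in\eta_{j+1}\}$ are independent, with probabilities
\[
P_j(y)=1(y\notin\rho_{j+1})\big(1-(1-p)^{VD\eta_j(y)}\big).
\]
The function $\kappa_j=\lambda D\eta_j-P_j$ satisfies
\begin{equation}\label{e:kappa}
0\le\kappa_j-1_{\rho_{j+1}}\lambda D\eta_j\le(\lambda D\eta_j)^2 .
\end{equation}
For bounded complex $\phi$ and $n=[Nt]$, set $O_t(\phi)=N^{-2}\sum_{x\in\rho_n}\phi(x)=\int_0^{n/N}X_s(\phi)ds$ and
\[
K_t(\phi)=\frac1N\sum_{j<n}\sum_y\kappa_j(y)\phi(y),\qquad
M_t(\phi)=\frac1N\sum_{j<n}\sum_y\big(\eta_{j+1}(y)-P_j(y)\big)\phi(y).
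\]
Summing the increments of $X(\phi)$, we get
\begin{equation}\label{e:dmp}
X_t(\phi)=X_0(\phi)+O_t\big(N(\lambda D\phi-\phi)\big)-K_t(\phi)+M_t(\phi).
\end{equation}
The process $M(\phi)$ is a martingale, and
\begin{equation}\label{e:qv}
\langle M(\phi)\rangle_t=N^{-2}\sum_{j<n}\sum_yP_j(y)(1-P_j(y))|\phi(y)|^2\le\lambda O_t(D|\phi|^2).
\end{equation}
The second moment of the envelope and Doob's inequality bound $X(1)$ and $M(\phi)$ in $L^2$. Then \eqref{e:dmp} with $\phi=1$ bounds $K(1)$. Thus, uniformly in $\|\phi\|_\infty\le1$,
\begin{equation}\label{e:L2}
\E\sup_t\big(X_t(1)^2+O_t(1)^2+K_t(1)^2+|M_t(\phi)|^2\big)\le C .
\end{equation}

Pairs within one generation are negligible. Indeed, let
\[
\Gamma=\sum_{j\le NT}\sum_{x,y\in\eta_j}(D+D_2)(x-y).
\]
In generation $j$ of the envelope, pairs with different initial ancestors contribute at most $C|\eta_0|^2\beta_{2j+1}$ to $\E\Gamma$. Pairs whose last common ancestor lived $i\ge0$ generations earlier contribute at most $C|\eta_0|\beta_{2i+1}$. Since $|\eta_0|\le CN$ and $V\ge N^{3/2}$,
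\begin{equation}\label{e:Gamma}
\E\Gamma\le CN^2V^{-1}\log N=o(N).
\end{equation}
Note also that $\sum_{j\le NT}\sum_y(D\eta_j(y))^2\le\Gamma$.

\subsection{The collision term}

\begin{lemma}\label{l:K}
For every $\xi\in\R^d$,
\[
\lim_{a\to\infty}\limsup_{R\to\infty}\E\sup_t\Big|K_t(e_\xi)-\frac1{2(2\pi)^d}\int_{\|k\|\le a}O_t(e_k)O_t(e_{\xi-k})\,dk\Big|=0 .
\]
\end{lemma}

\begin{proof}
By \eqref{e:scales} and Fourier inversion,
\[
I_t:=\frac1N\sum_{x,y\in\rho_{[Nt]}}D(x-y)e_\xi(y)=\frac1{(2\pi)^d}\int_\bT\hat D(k)O_t(e_k)O_t(e_{\xi-k})\,dk .
\]
By \eqref{e:kappa}, $K_t(e_\xi)$ differs by at most $C\Gamma/N$ from the part of the sum $\lambda I_t$ in which $y$ was infected no later than $x$. In the remaining part, interchange $x$ and $y$. As $|e_\xi(x)-e_\xi(y)|\le C_\xi N^{-1/2}$ for neighbours, we recover the first part, except for pairs infected at the same time. Hence
\[
\sup_t|2K_t(e_\xi)-\lambda I_t|\le C\Gamma/N+C_\xi N^{-1/2}K_T(1),
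\]
which tends to $0$ in $L^1$ by \eqref{e:L2} and \eqref{e:Gamma}.

Next take $\phi=e_k$ in \eqref{e:dmp} and rearrange:
\[
\big(1+N(1-\hat D(k))\big)O_t(e_k)=X_0(e_k)-X_t(e_k)-K_t(e_k)+M_t(e_k)+(1+\theta\hat D(k))O_t(e_k).
\]
By \eqref{e:L2}, $\E\sup_t|O_t(e_k)|^2\le C(1+N(1-\hat D(k)))^{-2}$ for all $k\in\R^d$. Let $a\ge2\|\xi\|+1$. If $k\in\bT$ and $\|k\|>a$, then $\xi-k$ is at distance at least $\|k\|/2$ from $(2\pi/h)\Z^d$. So Lemma \ref{l:rw}(iii) and the Cauchy--Schwarz inequality give
\begin{align*}
\E\sup_t\int_{\bT\setminus Q_a(0)}|\hat D(k)O_t(e_k)O_t(e_{\xi-k})|\,dk
&\le C\int_{\|k\|>a}|k|^{-4}dk+CN^{-2}\int_\bT|\hat D(k)|\,dk\\
&\le Ca^{d-4}+CN^{d/2-2}(\log R)^d .
\end{align*}
Since $d\le3$, $\lambda\to1$, and $\hat D\to1$ uniformly on $Q_a(0)$, the lemma follows.
\end{proof}

\subsection{Proof of Theorem \ref{t:conv}}

\emph{Tightness.} Recall that a sequence of processes is $C$-tight if it is tight and all its limit points are continuous. Let $\phi\in C_b^3$ be real. Then $N(\lambda D\phi-\phi)\to\Delta\phi/6+\theta\phi$ uniformly. By \eqref{e:L2}, the term in \eqref{e:dmp} involving $O$ is $C$-tight, and so is the integral in Lemma \ref{l:K} for fixed $a$. That lemma with $\xi=0$ shows that $K(1)$ is $C$-tight. So is $K(\phi)$, because $\kappa_j\ge0$.

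The jump of $M(\phi)$ at time $(j+1)/N$ is a sum of conditionally independent centred terms. Its fourth moment is at most $C_\phi N^{-4}\E(|\eta_j|^2+|\eta_j|)\le C_\phi N^{-2}$, so the largest jump tends to $0$ in $L^4$. By \eqref{e:qv} and Burkholder's inequality, $\E\sup_tM_t(\phi)^4\le C_\phi$. Also, by \eqref{e:L2} and \eqref{e:Gamma},
\begin{equation}\label{e:qv2}
\E\sup_t\big|\langle M(\phi)\rangle_t-O_t(\phi^2)\big|\to0 .
\end{equation}
Hence $M(\phi)$ is $C$-tight \cite[VI.3.26 and VI.4.13]{JS03}, and so is $X(\phi)$.

For compact containment, apply \eqref{e:dmp} to smooth functions $0\le\phi_a\le1$, with uniformly bounded derivatives, that vanish on $Q_a(0)$ and equal $1$ outside $Q_{a+1}(0)$. Dropping $K$ and using \eqref{e:qv}, we get
\[
\E\sup_tX_t(\phi_a)\le X_0(\phi_a)+Co_a+C\sqrt{o_a},\qquad o_a=\E O_T(Q_{a-1}(0)^c).
\]
By the first moment bound and the convergence of $X_0^R$, the right side tends to $0$ as $a\to\infty$, uniformly in $R$. Thus $(X^R)$ is $C$-tight by Jakubowski's criterion \cite[Theorem II.4.1]{Per02}.

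\emph{Identification of the limit.} The rescaled envelope $\bar X^R\ge X^R$ satisfies \eqref{e:dmp} with $K=0$. By the same estimates it converges to super-Brownian motion $\bar X$ with generator $\Delta/6$ and drift $\theta$ (compare \cite[Proposition 4.3]{FP16}). Pass to a subsequence and use Skorohod's representation, so that $(X^R,\bar X^R)\to(X,\bar X)$ a.s. and $X\le\bar X$.

As $\mu$ is regular, $\bar X$ has a jointly continuous local time $\bar L$, with compact support on bounded time intervals (\cite{Sug89}; see \cite[Theorem 2.2]{LPZ14}). Therefore $\int_0^tX_s\,ds$ has the density
\[
L_t(x)=\limsup_{r\downarrow0}\,(2r)^{-d}\int_0^tX_s(Q_r(x))\,ds,
\]
and $0\le L_t-L_s\le\bar L_t-\bar L_s$ for $s<t$. In particular $t\mapsto L_t(x)$ is continuous for every $x$, and $t\mapsto L_t$ is continuous in $L^2(\R^d)$. The measures $X_s(dx)\,ds$ and $d_sL_s(x)\,dx$ agree, so
\[
\int_0^tX_s(L_s\phi)\,ds=\int\phi(x)\int_0^tL_s(x)\,d_sL_s(x)\,dx=\frac12\int L_t^2\phi\,dx .
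\]

We have $O^R_t(e_k)\to\int L_te_k\,dx$ boundedly. By Lemma \ref{l:K} and Plancherel's theorem, $K_t^R(e_\xi)\to\frac12\int L_t^2e_\xi\,dx$ in probability. Fourier inversion and \eqref{e:L2} extend this from $e_\xi$ to every $\phi\in C_c^\infty$. By \eqref{e:dmp}, $M^R_t(\phi)$ then converges in probability to the continuous process $M_t(\phi)$ defined by \eqref{e:MP}. The fourth moment bound and \eqref{e:qv2} show that $M(\phi)$ is a martingale for the filtration of $X$, with the required quadratic variation. The extension to $\phi\in C_c^2$ follows by approximation. So $X$ solves \eqref{e:MP}, and Theorem \ref{t:LPZ}(a) completes the proof.\qed

\section{The finite-size criterion in $d=2,3$}\label{s:crit}

We prove Proposition \ref{p:crit}. Fix $0\le\theta_0<\theta_1$. In this section ``bounded'' means $\theta_1$-bounded, and a box is a product of closed intervals of length at least $1$.

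\subsection{Thick clusters}

Let $G=\sum_{n=0}^ND_n$ and $\cE(A)=\sum_{x,y\in A}G(x-y)$. Call a set of vertices \emph{$\delta$-thick} if it has a subset $A$ with
\[
|A|\ge\delta N^2,\qquad\cE(A)\le N^2/\delta .
\]
Every cube of side $1$ is $\delta_0$-thick for some constant $\delta_0>0$. To see this, keep each of its vertices with probability $1/N$. The resulting set has about $N^2$ elements, and $\E\cE\le CN^2$. From now on $\delta\le\min(\delta_0,4^{-4})$.

\begin{lemma}\label{l:one}
In bounded percolation,
\[
\P\big(x\lra Q_1(x)^c\text{ and the cluster of $x$ is not $\delta$-thick}\big)\le C\delta^{1/4}/N .
\]
\end{lemma}

\begin{proof}
Let $n=3\lceil\delta^{1/4}N\rceil\le N$. Run the epidemic from $\{x\}$, and let $A=\rho_{n+1}$. By Lemma \ref{l:arm},
\[
\P(x\lra Q_1(x)^c,\ \eta_n=\emptyset)\le C(n/N)q(1/4)\le C\delta^{1/4}/N .
\]
Next we use an argument from \cite{KN09}. If $|A|<\delta N^2$, there is a first $j\in[n/3,2n/3]$ with $|\eta_j|\le3\delta N^2/n$. Apply \eqref{e:surv} to the first $n/3$ generations, and again to each vertex of $\eta_j$. This gives
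\[
\P(\eta_n\ne\emptyset,\ |A|<\delta N^2)\le\frac Cn\cdot\frac{3\delta N^2}n\cdot\frac Cn\le\frac{C\delta^{1/4}}N .
\]
Finally, split pairs of particles of the envelope at their last common ancestor. By \eqref{e:scales},
\[
\E\cE(A)\le CN\sum_{i,j,l\le N}D_{i+j+l}(0)\le CN\Big(1+\sum_{s=1}^{3N}s^2\beta_s\Big)\le CN .
\]
Hence $\P(\cE(A)>N^2/\delta)\le C\delta/N$.
\end{proof}

Let $m\ge10$. Say that $z\in\R^d$ is \emph{$\delta$-good} for a configuration if, in its restriction to $Q_{2m}(z)$, every cluster that meets both $Q_{m+2}(z)$ and $Q_{2m-1}(z)^c$ is $\delta$-thick.

\begin{lemma}\label{l:good}
(a) In bounded percolation, $\P(z\text{ is not $\delta$-good})\le C_m\delta^{1/4}$.

(b) Let $\cH$ be the set of vertices connected to a box $F$, in a configuration for which $z$ is $\delta$-good. If $\cH$ meets $Q_{m+2}(z)$, then $\cH\cap Q_{2m}(z)$ is $\delta$-thick.
\end{lemma}

\begin{proof}
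Write $Q_r$ for $Q_r(z)$.

(a) Delete all edges not contained in $Q_{2m}$. Let $\cK$ be the set of vertices connected to $Q_{m+2}$ within $Q_{m+4}$. Let $W$ be the set of vertices outside $Q_{m+4}$ joined to $\cK$ by an open edge. An open path from $Q_{m+2}$ to $Q_{2m-1}^c$ leaves $\cK$ for the last time through some $y\in W$, and then reaches $Q_1(y)^c$. Given $\cK$ and $W$, the edges with no endpoint in $\cK$ form a bounded percolation. By Lemma \ref{l:one}, it suffices to show that $\E|W|\le C_mN$.

Let $u(x)=\P(x\in\cK\cup W)$ and $v=u1_{Q_{m+4}}$. Considering the last edge of a path, we get $u\le\lambda Dv$ outside $Q_{m+2}$, where $\lambda=1+\theta_1/N$. Take a smooth $0\le\phi\le1$ that vanishes on $Q_{m+7/2}$ and equals $1$ outside $Q_{m+4}$. Then
\[
\E|W|+\sum_x\phi v=\sum_x\phi u\le\lambda\sum_xvD\phi .
\]
The function $\lambda D\phi-\phi$ vanishes on $Q_{m+3}$ and is at most $C_m/N$ elsewhere. Outside $Q_{m+3}$ we have $v\le q(1)\le C/N$. Hence $\E|W|\le C_mN^3N^{-2}$, as required.

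(b) If $F$ meets $Q_{2m-1}$, then $\cH\cap Q_{2m}$ contains a cube of side $1$. Otherwise it contains a cluster of the restricted configuration that meets both $Q_{m+2}$ and $Q_{2m-1}^c$.
\end{proof}

\subsection{Joining two thick sets}

The next lemma replaces the finite energy property. It needs no upper bound on the two sets.

\begin{lemma}\label{l:bridge}
Given $r\ge1$, $\delta>0$ and $0<\eps\le1$, there are $L>r+1$ and $c_*>0$ such that the following holds. Let $A,A'\subset\bL$ be disjoint, and suppose that $A\cap Q_r(z)$ and $A'\cap Q_r(z)$ are $\delta$-thick. Open the edges of $Q_L(z)$ independently, with probability at least $\eps/(NV)$ if they have an endpoint in $A\cup A'$, and at least $1/V$ otherwise. Then $\P(A\lra A'\text{ in }Q_L(z))\ge c_*$.
\end{lemma}

\begin{proof}
By monotonicity we may take the two probabilities to be exactly $\eps/(NV)$ and $(1-1/N)/V$. A \emph{link} is a self-avoiding path in $Q_L(z)$ from $A$ to $A'$ whose interior vertices avoid $A\cup A'$. Let $\varpi$ be the probability that some link is open. Put
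\[
g=\sum_{n\ge1}(1-1/N)^nD_n,\qquad H(\gamma)=\sum_{i<j}g(\gamma_i-\gamma_j).
\]
Note that $\|g\|_\infty\le CV^{-1}\log N\le1/2$.

\emph{Step 1: the probability of a unique link.} Let $\gamma$ be a link of length $|\gamma|\le3N$. If some other link is open, then one of the following occurs without using the edges of $\gamma$:
\begin{itemize}
\item some link is open;
\item two distinct interior vertices $\gamma_i,\gamma_j$ are joined by an open path avoiding $A\cup A'$;
\item an interior vertex $\gamma_i$ is joined to $A\cup A'$ by an open path that meets this set only at its end.
\end{itemize}
To see this, cut the other link at its visits to the interior of $\gamma$, and take a piece that is not an edge of $\gamma$.

The first event has probability at most $\varpi$. For given $i,j$ the second has probability at most $g(\gamma_i-\gamma_j)$. For given $i$, summing over paths bounds the probability of the third by $\eps/N$ times the probability that the random walk from $\gamma_i$ hits $A\cup A'$, hence by $1/N$. All these events are increasing and independent of the edges of $\gamma$. By Harris' inequality,
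\[
\P(\gamma\text{ is the only open link})\ge c\,\eps^2N^{-2}V^{-|\gamma|}(1-\varpi)e^{-2H(\gamma)} .
\]
These events are disjoint for distinct $\gamma$. So for every $K$,
\begin{equation}\label{e:links}
\varpi\ge c\,\eps^2e^{-2K}(1-\varpi)N^{-2}\sum_{\gamma:\,|\gamma|\le3N,\ H(\gamma)\le K}V^{-|\gamma|}.
\end{equation}
It remains to choose $K$ and $L$ so that the last sum is at least $c_{r,\delta}N^2$.

\emph{Step 2: hitting a thick set.} Let $\Sigma\subset A\cap Q_r(z)$ satisfy $|\Sigma|\ge\delta N^2$ and $\cE(\Sigma)\le N^2/\delta$. Let $J$ be the number of visits of the random walk to $\Sigma$ at times $0,\dots,N$, and write $\P_x$ for the law of the walk from $x$. By symmetry and Lemma \ref{l:rw}(iv),
\[
\sum_{x\in Q_{r+1}(z)}\E_xJ\ge|\Sigma|\sum_{n\le N}\P(\|S_n\|\le1)\ge cN|\Sigma| .
\]
Also $\sum_x\E_xJ^2\le2(N+1)\cE(\Sigma)$. The Cauchy--Schwarz inequality yields
\begin{equation}\label{e:cap}
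\sum_{x\in Q_{r+1}(z)}\P_x(\text{the walk hits $A$ by time }N)\ge c\delta^3N^3,
\end{equation}
and the same holds for $A'$.

\emph{Step 3: counting links.} Let $\nu$ give mass $V^{-3N}$ to each walk $\gamma$ of length $3N$ in $\bL$, with arbitrary starting point. Let $E$ be the set of walks with $\gamma_N\in Q_{r+1}(z)$ that visit $A$ during $[0,N]$ and $A'$ during $[2N,3N]$. By Lemma \ref{l:rw}(ii), $D_N(x-y)\ge c_rN^{-3}$ for $x,y\in Q_{r+1}(z)$. Condition on $\gamma_N$ and $\gamma_{2N}$, reverse the first third of the walk, and use \eqref{e:cap} twice. This gives $\nu(E)\ge c_1N^3$, with $c_1=c_r\delta^6$.

The set $\{\gamma_N\in Q_{r+1}(z)\}$ has mass at most $C_rN^3$, and under $\nu$ normalized on this set the steps are independent with law $D$. Under this probability measure the walk leaves $Q_L(z)$ with probability at most $C(L-r-1)^{-2}$. It fails to be self-avoiding with probability at most $CN\sum_{s\le3N}\beta_s=o(1)$. Since $\beta_{n+s}\le V^{-1}(ns)^{-d/4}$, we also have
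\[
\E H\le CN\sum_{n\ge1}e^{-n/N}\sum_{s=1}^{3N}\beta_{n+s}\le CN^{3-d/2}/V\le C .
\]
So we can choose $K$ and $L$, depending only on $r$ and $\delta$, such that the self-avoiding walks in $E$ that stay in $Q_L(z)$ and have $H\le K$ carry mass at least $c_1N^3/2$.

Each of these walks has a subpath that is a link with $H\le K$. The walks containing a given link $\gamma$ as a subpath have mass at most $3NV^{-|\gamma|}$. Hence the sum in \eqref{e:links} is at least $c_1N^2/6$.
\end{proof}

\subsection{Reaching a target box}

\begin{proposition}\label{p:ext}
Given $\alpha,\eps\in(0,1]$, there is $\eps_1>0$ such that for every $m\ge10$ and every sufficiently small $\delta$ there are $L\ge2m$ and $k_0$ with the following property.

Let $F\subset\Lambda$ be boxes and let $\cR\subset\bL$. Let $Z\subset m\Z^d$ have at least $k_0$ elements, and suppose that for each $z\in Z$,
\[
Q_L(z)\subset\Lambda,\qquad\cR\cap Q_{2m}(z)\text{ is $\delta$-thick},\qquad\P_{\theta_0}(Q_m(z)\lra F\text{ in }\Lambda)\ge1-\eps_1 .
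\]
Let $\omega$ be percolation with parameter $p(\theta_0)$ on the edges of $\Lambda$ that have no endpoint in $\cR$. Let $\zeta$ be an independent percolation with parameter $\eps/(NV)$ on all edges of $\Lambda$. Then
\[
\P(\cR\lra F\text{ in }\omega\cup\zeta)\ge1-\alpha .
\]
\end{proposition}

\begin{proof}
We may assume that $\cR\cap F=\emptyset$. Let $\cH$ be the set of vertices connected to $F$ in $\omega$, and let $U$ be the number of edges of $\Lambda$ between $\cH$ and $\cR$. Fix $t$ with $e^{-\eps t}\le\alpha/4$. On $\{U\ge tNV\}$, one of these edges is open in $\zeta$ with conditional probability at least $1-\alpha/4$.

We claim that for each $z\in Z$,
\begin{equation}\label{e:near}
\P\big(U<tNV,\ \cH\cap Q_{m+2}(z)=\emptyset\big)\le2e^{Ct}\eps_1 .
\end{equation}
Extend $\omega$ independently to a percolation $\tilde\omega$ with parameter $p(\theta_0)$ on all edges of $\Lambda$. Let $W$ be the set of vertices of $\cR$ joined to $\cH$ by an edge open in $\tilde\omega$. Condition on a value of $\cH$ for which the event in \eqref{e:near} holds. Then $W\cap Q_{m+1}(z)=\emptyset$, and $|W|\le4tN$ with probability at least $1/2$. Given also such a $W$, the edges with no endpoint in $\cH$ keep their law. By Lemma \ref{l:arm} and Harris' inequality, with probability at least $(1-C/N)^{4tN}\ge e^{-C't}$ no $y\in W$ is joined to $Q_1(y)^c$ by such edges. In that case $F$ is not connected to $Q_m(z)$ in $\tilde\omega$, since a connecting path would leave $\cH$ for the last time through $W$. The probability that $F$ is not connected to $Q_m(z)$ is at most $\eps_1$, and \eqref{e:near} follows.

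Choose $\eps_1$ so that the right side of \eqref{e:near} is at most $\alpha/8$. This choice does not involve $m$. For small $\delta$, Lemma \ref{l:good} applied to $\omega$ now gives
\[
\P\big(U<tNV,\ \cH\cap Q_{2m}(z)\text{ is not $\delta$-thick}\big)\le\alpha/4 .
\]
By Markov's inequality, with probability at least $1-\alpha/2$ either $U\ge tNV$, or $\cH\cap Q_{2m}(z)$ is $\delta$-thick for at least half of the points $z\in Z$.

In the latter case take $L$ and $c_*$ from Lemma \ref{l:bridge} with $r=2m$. Among these points select $c_{m,L}k_0$ whose cubes $Q_L(z)$ are disjoint. Given $\cH$, the edges of $\omega$ with no endpoint in $\cH\cup\cR$ keep their law, and so does $\zeta$. By Lemma \ref{l:bridge}, each selected cube independently contains a connection from $\cR$ to $\cH$ with probability at least $c_*$. If $k_0$ is large, all of them fail with probability at most $\alpha/4$. The three error probabilities add up to at most $\alpha$.
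\end{proof}

\subsection{Proof of Proposition \ref{p:crit}}

\emph{Parameters.} Let $\alpha>0$ be a small constant, depending only on $d$, to be fixed in \eqref{e:peierls}. Put $M=144d$ and $\eps=\min(1,(\theta_1-\theta_0)/M)$. Take $\eps_1$ from Proposition \ref{p:ext}, and let $\eps_0=\eps_1^{d2^d}$.

After increasing $m$, we may assume that $m\ge10$ and that the hypothesis holds with $Q_{m-1}(0)$ in place of $Q_m(0)$. Choose $\delta$ small in terms of $m$. Take $L$ and $k_0$ from Proposition \ref{p:ext}, and then a large integer $k\ge\max(2k_0,L)$. Set
\[
w=km,\qquad\ell=4dw,\qquad n=2\ell .
\]

\emph{Steering.} Regard $\Z^2$ as a subset of $\Z^d$. For $v\in\Z^2$ let $\Lambda_v=Q_{5\ell}(\ell v)$. For $0\le j\le d$ let $B_{v,j}$ be the box centred at $\ell v$ with half-width $2\ell-(d-j)w$ in the first $j$ coordinates and $3\ell+jw$ in the others. Thus $B_{v,0}=Q_{3\ell}(\ell v)$ and $B_{v,d}=Q_{2\ell}(\ell v)$. We claim that for $1\le j\le d$ and every $z$ within distance $w$ of $B_{v,j-1}$,
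\begin{equation}\label{e:steer}
\P_{\theta_0}\big(Q_m(z)\lra B_{v,j}\text{ in }\Lambda_v\big)\ge1-\eps_1 .
\end{equation}

The $w$-neighbourhood of $B_{v,j-1}$ differs from $B_{v,j}$ only in coordinate $j$. Choose $z'\in\bL$ in this neighbourhood with $\|z'-z\|\le1$. Its distance $r$ from $B_{v,j}$ is at most $5\ell/4$, while all half-widths of $B_{v,j}$ are at least $7\ell/4$. If $r\le m-2$, the claim is trivial.

Otherwise cover $Q_{r+2}(z')\setminus Q_{r+1}(z')$ by $d2^d$ congruent pieces. A piece is specified by a coordinate of $x-z'$ of largest modulus and by the weak signs of all its coordinates. By hypothesis, $Q_{m-1}(z')$ is connected within $Q_{r+2}(z')\subset\Lambda_v$ to some piece with probability at least $1-\eps_0$. By symmetry and Harris' inequality, it is so connected to any given piece with probability at least $1-\eps_1$. The piece with largest coordinate $j$ and with all signs pointing from $z'$ towards $\ell v$ lies in $B_{v,j}$. This proves \eqref{e:steer}.

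\emph{The exploration.} Let $\omega$ have law $\P_{\theta_0}$. For $v\in\Z^2$ and $1\le j\le d$, let $\zeta_{v,j}$ be independent percolations on the edges of $\Lambda_v$ with parameter $\eps/(NV)$. Any cube $Q_{2m}(z)$ meets the domains of at most $M$ of them. In particular, the union of $\omega$ with any fixed collection of them is a bounded percolation. Suppose for a contradiction that there is no infinite cluster under $\P_{\theta_1}$.

Let $F_0=Q_{K\ell}(0)$ with $K$ a large integer. At each moment, let $\cR$ be the set of vertices connected to $F_0$ in the union of $\omega$ and the $\zeta_{v,j}$ added so far; initially none has been added. As long as $\cR$ meets $B_{v,0}$ for some untested $v$, we \emph{test} the first such $v$ in a fixed order. This means that we add $\zeta_{v,1},\dots,\zeta_{v,d}$ in $d$ successive steps. The site $v$ \emph{fails} if $\cR$ misses $B_{v,d}$ at the end of its test. By our assumption the procedure terminates a.s.

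The history of the exploration consists of the successive values of $\cR$. It depends only on edges with an endpoint in the current $\cR$. Given the history, therefore, the other edges of $\omega$ and the unused $\zeta_{v,j}$ keep their laws.

Call step $j$ of the test of $v$ \emph{prepared} if, just before it, $\cR\cap Q_{2m}(z)$ is $\delta$-thick for at least $k/2$ points $z\in m\Z^d$ within distance $w$ of $B_{v,j-1}$. This is determined by the history. Call $v$ \emph{unlucky} if some prepared step $j$ of its test ends with $\cR\cap B_{v,j}=\emptyset$. By \eqref{e:steer} and Proposition \ref{p:ext}, a tested site is unlucky with conditional probability at most $d\alpha$. Each site is tested at most once. So for finite $\Gamma\subset\Z^2$,
\begin{equation}\label{e:unlucky}
\P(\text{all }v\in\Gamma\text{ are unlucky})\le(d\alpha)^{|\Gamma|}.
\end{equation}

\emph{Unprepared steps.} Call $z\in m\Z^d$ \emph{bad} if it is not $\delta$-good for the union of $\omega$ with some collection of the $\zeta_{v,j}$. By Lemma \ref{l:good}(a) this has probability at most $2^MC_m\delta^{1/4}$. Points at mutual distances greater than $4m$ are bad independently. A \emph{chain} is a sequence of $k$ distinct points of $m\Z^d$ with consecutive points at distance $m$. Call $v$ \emph{defective} if some chain in $Q_{4\ell}(\ell v)$ has more than $k/2$ bad points. Then
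\[
\P(v\text{ is defective})\le(32dk+1)^d\,3^{dk}\,2^k\,\big(2^MC_m\delta^{1/4}\big)^{k/(2\cdot9^d)}\le\alpha,
\]
provided that $\delta$ is small in terms of $m$ and $k$ is then large. This event depends only on edges in $\Lambda_v$. Hence
\begin{equation}\label{e:defect}
\P(\text{all }v\in\Gamma\text{ are defective})\le\alpha^{|\Gamma|/121}.
\end{equation}

Suppose that $v$ is not defective and that $\cR$ meets $B_{v,j-1}$ before step $j$. The set of $z\in m\Z^d$ with $\cR\cap Q_m(z)\ne\emptyset$ is connected under steps of length $m$, and it has diameter greater than $2w$ because $\cR\supset F_0$. It therefore contains a chain within distance $w$ of $B_{v,j-1}$. By Lemma \ref{l:good}(b), step $j$ is prepared. By induction on $j$, every site that fails is defective or unlucky. From \eqref{e:unlucky} and \eqref{e:defect} we obtain, for small $\alpha$,
\begin{equation}\label{e:peierls}
\P(\text{all }v\in\Gamma\text{ fail})\le2^{|\Gamma|}\big((d\alpha)^{|\Gamma|/2}+\alpha^{|\Gamma|/242}\big)\le10^{-|\Gamma|}.
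\end{equation}

\emph{Conclusion.} When the exploration ends, the set $A=\{v:\cR\cap B_{v,d}\ne\emptyset\}$ is finite and contains $[-K,K]^2\cap\Z^2$. If $v\notin A$ is adjacent to $v'\in A$, then $B_{v',d}\subset B_{v,0}$, so $v$ was tested and failed. Hence a.s. the failed sites contain a circuit, with diagonal steps allowed, that surrounds $[-K,K]^2$. By \eqref{e:peierls} this has probability at most $\sum_{s\ge K}s8^s10^{-s}$, which is less than $1$ for large $K$. This contradiction proves that $p_c\le p(\theta_1)$.\qed

\section{Collision estimates in $d\ge4$}\label{s:mean}

We prove Proposition \ref{p:mean}. By the choice of $N$, for each fixed $T>1$,
\begin{equation}\label{e:sums}
N\sum_{s\le TN}s\beta_s\le C,\qquad N\sum_{N/T<s\le TN}s\beta_s\to0,\qquad\sum_{s\le TN}s^2\beta_s\to0,\qquad N^3\beta_N\to0 .
\end{equation}
Moreover, for each fixed $\delta>0$,
\begin{equation}\label{e:bd}
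N\Big(D_2(0)+\sum_{3\le s\le\delta N}\frac{s+1}2D_s(0)\Big)\to b_d .
\end{equation}
For $d\ge5$ this follows by dominated convergence from $R^dD_s(0)\to f_s(0)$. For $d=4$, Lemma \ref{l:rw}(ii) gives $D_s(0)\sim9/(4\pi^2R^4s^2)$ as $s,R\to\infty$. So the left side of \eqref{e:bd} is asymptotic to $9\log N/(8\pi^2\log R)$, which tends to $9/(2\pi^2)$.

\begin{proof}[Proof of \eqref{e:meanlow}]
Let $c_l$ be the expected number of collisions $(u,u')$ with $u$ in generation $l\le N$. Such a collision has \emph{type} $(i,j)$ if $u$ and $u'$ are $i$ and $j$ generations below their last common ancestor. Here $1\le i\le l$ and $0\le j\le i$. If $j\ge1$, the first steps of the two branches must differ. If $j=i$, then $u'$ is the earlier particle with probability $1/2$. Hence
\[
c_l=\sum_{i=1}^l\sum_{j=0}^i\lambda^{l+j}\big(1-\tfrac121_{\{j=i\}}\big)\big(D_{i+j}(0)-1_{\{j\ge1\}}V^{-1}D_{i+j-2}(0)\big).
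\]
The types $(1,0)$ and $(1,1)$ contribute $0$, and the type $(2,0)$ contributes $\lambda^lD_2(0)$. For $3\le s\le l$, the factors $1-\frac121_{\{j=i\}}$ with $i+j=s$ add up to $(s+1)/2$. The remaining subtracted terms total $O(1/(NV))$.

By \eqref{e:sums}, types with $i+j>\delta N$ contribute $o(1/N)$. For the others, $\lambda^j=1+O(\delta)$. So \eqref{e:bd} shows that $N\lambda^{-l}c_l\to b_d$ uniformly for $l/N$ in compact subsets of $(0,1]$. Also $Nc_l\le C$ for all $l\le N$. Consequently
\begin{equation}\label{e:cl}
\sum_{l\le n}\lambda^{n-l}c_l\to e^{\theta\eps}b_d\eps .
\end{equation}
The left side bounds the expected number of particles in generation $n$ that are not clean. As $\lambda^n\to e^{\theta\eps}$, this gives \eqref{e:meanlow}.
\end{proof}

\begin{proof}[Proof of \eqref{e:meanup}]
A child of a retained particle fails to be retained exactly when it suffers a collision with a retained particle, and that particle is unique. Thus $\E|\eta_l|=\lambda\E|\eta_{l-1}|-c_l'$, where $c_l'$ counts those collisions $(u,u')$ in $c_l$ for which $u'$ and the parent of $u$ are both retained. By \eqref{e:cl}, it suffices to prove
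\begin{equation}\label{e:secondorder}
c_l-c_l'\le C\eps/N,\qquad l\le n .
\end{equation}

Let $(u,u')$ have type $(i,j)$, and put $s=i+j$. Let $\cT$ be the tree formed by $u$, $u'$ and their ancestors. Identifying $u$ with $u'$ turns $\cT$ into a graph $\cT^*$, which consists of a path attached to a cycle of length $s$.

If $(u,u')$ is not counted in $c_l'$, then $u'$ or the parent of $u$ is not clean. So there is a second collision $(v,v')$ with $v\in\cT\setminus\{u\}$, and both $v$ and $v'$ are earlier than $u$. Let $v''$ be the last particle of $\cT$ on the ancestral line of $v'$, and suppose that $v'$ is $r\ge0$ generations below it. Let $\Delta$ be the distance from $v$ to $v''$ in $\cT^*$. Since $v\ne v'$ and neither $v$ nor $v''$ equals $u$, we have $r+\Delta\ge1$.

Fix the shape of this configuration, and give its edges independent displacements with law $D$. On $\{Y_u=Y_{u'}\}$, the difference $Y_v-Y_{v'}$ is a signed sum of $r+\Delta$ displacements: those from $v''$ to $v'$, and those on a geodesic from $v$ to $v''$ in $\cT^*$. This sum vanishes with probability at most $C\beta_{r+\Delta}$. The geodesic misses at least half of the edges of the cycle. So, given these displacements, $Y_u=Y_{u'}$ has probability at most $C\beta_s$.

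There are at most $2n$ choices of $v$, and at most three choices of $v''$ for each $\Delta$. The configuration has at most $3n$ edges. By \eqref{e:sums},
\[
c_l-c_l'\le C\Big(\sum_{s\le2N}s\beta_s\Big)\,n\,\Big(\sum_{s'\le3N}(s'+1)\beta_{s'}\Big)\le\frac{Cn}{N^2},
\]
which is \eqref{e:secondorder}.
\end{proof}

\section{Oriented percolation and survival in $d\ge4$}\label{s:high}

We prove Proposition \ref{p:high} by a block construction in the spirit of \cite{BDS89,DP99}. Fix $\theta>b_d$. Choose $\eps\le1$ with $e^{\theta\eps}(1-b_d\eps)>1$, and let $n=[\eps N]$.

\subsection{Mass propagation of clean particles}

\begin{lemma}\label{l:prop}
There are an integer $k$ and constants $\ell,a>0$ with the following property. Let $t=kn$ and $\|y\|\le4\ell$. In the envelope started from $0$, the expected number of clean particles of generation $t$ that lie in $Q_\ell(y)$, and whose ancestral line stays in $Q_a(0)$, is at least $4$.
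\end{lemma}

\begin{proof}
Let $\nu$ be the mean measure of the positions of the clean particles of generation $n$. It is invariant under the symmetries of the lattice, and $\nu\le\lambda^nD_n$. By \eqref{e:meanlow} its mass is at least some $\gamma>1$ independent of $R$. So the normalization of $\nu$ has mean zero, bounded third moments and covariance $\sigma_R^2I$. Here $\sigma_R$ is bounded above, and it is bounded below by Lemma \ref{l:rw}(i). The multivariate Berry--Esseen theorem gives
\[
\nu^{*k}(Q_{\sqrt k}(y))\ge c\gamma^k,\qquad\|y\|\le4\sqrt k,
\]
for large $k$, uniformly in large $R$. Fix $k$ so that in addition $c\gamma^k\ge6$, and put $\ell=\sqrt k$.

The measure $\nu^{*k}$ is the mean measure of those particles of generation $t$ whose ancestor in generation $(i+1)n$ is clean within the family of their ancestor in generation $in$, for each $i<k$. Suppose such a particle is not clean. Then for some $i$, a member of its line in generation $in+s_1$, with $1\le s_1\le n$, collides with a particle $u'$, and their last common ancestor lies in generation $in-s_2$ with $s_2\ge1$. If $u'$ is $s_3$ generations below that ancestor, the collision has probability at most $C\beta_{s_1+s_2+s_3}$. So the expected number of such particles is at most $C_k\sum_{s\le3t}s^2\beta_s=o(1)$, by \eqref{e:sums}.

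Finally, by Lemma \ref{l:rw}(iv) we can choose $a$ so that the expected number of particles of generation $t$ whose line leaves $Q_a(0)$ is at most $1$.
\end{proof}

\subsection{Proof of Proposition \ref{p:high}}

Constants may now depend on $k$, $\ell$ and $a$. Let $K$ be a large integer. For integers $j\ge0$ and $i$ with $i+j$ even, put $B_{j,i}=Q_\ell(3\ell(j,i,0,\dots,0))$. Let $G_t=\sum_{s=0}^tD_s$. For a particle $u$ and sets of particles $\cO,\cO'$, define
\[
\psi(u;\cO,\cO')=\sum_{u'\in\cO}G_t(Y_u-Y_{u'})+\sum_{u'\in\cO'\setminus\{u\}}(G_t*G_t)(Y_u-Y_{u'}),
\]
where both sums are restricted to $\|Y_u-Y_{u'}\|\le2a$.

\emph{The construction.} We run the branching random walk in stages of $t$ generations, deleting some particles along the way. In generation $jt$, finitely many sites $(j,i)$ are \emph{occupied}. Each carries a set $A_{j,i}$ of $KN$ particles in $B_{j,i}$, called \emph{roots}. All other particles of this generation are deleted. Let $\cO_j$ be the set of undeleted particles of earlier generations. We maintain the condition
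\begin{equation}\label{e:inv}
\psi\Big(u;\cO_j,\bigcup_iA_{j,i}\Big)\le1/K\quad\text{for every root }u .
\end{equation}

At the start only $(0,0)$ is occupied. To find $A_{0,0}$, take $2KN$ independent uniform vertices of $B_{0,0}$. For each of them the mean of $\psi$ is at most $C_KN^3h^d=o(1)$, by \eqref{e:sums}. So some $KN$ of them satisfy \eqref{e:inv}. They are distinct, because $(G_t*G_t)(0)\ge1$.

In stage $j$ the roots reproduce for $t$ generations, and any particle born at distance greater than $a$ from its root is deleted at once. Let $\cZ$ be the resulting set of particles, including the roots, and let $\cZ'$ be its last generation. The site $(j,i)$ \emph{overflows} if some generation of $\cZ$ contains more than $K^2N$ descendants of $A_{j,i}$. From the first such generation onwards these descendants are deleted, although we still count them in $\cZ$. A particle $u\in\cZ'$ is a \emph{candidate} if
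\begin{itemize}
\item[(a)] neither $u$ nor any of its ancestors born in this stage has the same position as an earlier particle of $\cO_j\cup\cZ$;
\item[(b)] $\psi(u;\cO_j\cup(\cZ\setminus\cZ'),\cZ')\le1/K$.
\end{itemize}
An occupied site $(j,i)$ is \emph{open} if it does not overflow and each of the two boxes $B_{j+1,i\pm1}$ contains at least $KN$ candidates descending from $A_{j,i}$. A site $(j+1,i)$ is occupied if one of $(j,i\pm1)$ is open. In that case $A_{j+1,i}$ consists of $KN$ such candidates, chosen by a fixed rule. By (b), condition \eqref{e:inv} holds at the next stage.

\emph{Sites are open with high probability.} Condition on the first $jt$ generations, and fix an occupied site $(j,i)$ and one of the two boxes. By Doob's inequality, the site overflows with probability at most $C/K$.

Count the particles of $\cZ'$ in the box that descend from $A_{j,i}$ and are clean within the family of their own root. By Lemma \ref{l:prop}, this number is a sum of $KN$ independent variables with means at least $4$. Their second moments are at most $CN$. So the number is at least $3KN$ with probability at least $1-C/K$.

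Such a particle can violate (a) only through a collision with $\cO_j$ or with the family of another root. By the first moment bound and \eqref{e:inv}, the expected number of these violations is at most $KN\cdot C/K=CN$.

To treat (b), we bound the expected sum of $\psi$ over all $u\in\cZ'$ descending from $A_{j,i}$. By the deletion rules, there are at most $C_KN^2$ particles of $\cO_j$ and at most $C_KN$ roots within distance $4a$ of $B_{j,i}$. Since $u$ is $t$ steps from its root, Lemma \ref{l:rw}(i) shows that $\cO_j$ and the families of the other roots contribute at most
\[
C_K\big(N\cdot N^2\cdot t\beta_t+N\cdot N\cdot t^2\beta_t\big)=o(N).
\]
Splitting at the last common ancestor, we see that the family of the root of $u$ contributes at most $C_KN\sum_{s\le4t}s^2\beta_s=o(N)$. Both estimates use \eqref{e:sums}. Hence the expected number of violations of (b) is $o(N)$.

By Markov's inequality, $(j,i)$ is open with conditional probability at least $1-C/K-o(1)$, where $C$ does not depend on $K$. Given the past, this event depends only on the families of roots within a fixed distance of $B_{j,i}$, and that distance does not depend on $K$. Declare unoccupied sites open for the purpose of comparison, and apply the domination theorem of Liggett, Schonmann and Stacey \cite{LSS97} at each level. For $K$ and then $R$ large, the open sites dominate supercritical independent oriented site percolation. So with positive probability there are occupied sites at every level.

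\emph{Coupling with percolation.} Define retained particles as in Section \ref{s:env}, among the undeleted particles only. By (a), all roots are retained. Consider a retained particle at $x$, and a neighbour $y$ of $x$ that carries no retained particle of the same or an earlier generation. Declare the edge between $x$ and $y$ open if the particle has a child at $y$, and closed otherwise.

No edge is assigned twice. All deletions in a generation are decided before its children are sampled. So each assigned edge is open with conditional probability $p(\theta)$, and sampling the remaining edges independently produces the law $\P_\theta$. Every retained particle is connected to the finite set $A_{0,0}$. Hence an infinite cluster exists with positive probability, and $p_c\le p(\theta)$.\qed

\end{document}
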